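\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[2]{\medskip\noindent #1.\,\underline{#2}\par\nopagebreak\smallskip}
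\newcommand{\claim}[1]{\medskip\noindent\underline{{\it Claim }#1}\par\nopagebreak\smallskip}

\begin{document}

\title{\bf A DE GIORGI THEOREM FOR VECTOR MINIMIZERS\\ WITH TWO CONNECTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the bounded entire minimizers of the vector Allen--Cahn energy in dimension $n\le7$, when the two wells are joined by two nondegenerate connections and the planar solution joining these is unique and nondegenerate. Every minimizer depends on at most two variables. No symmetry and no a priori localization of the interface is assumed.
\end{abstract}

\section{Introduction}

The subject of this paper is the classification of entire solutions of
\begin{equation}\label{system}
\Delta u-W_u(u)=0,\qquad u:\R^n\to\R^m,
\end{equation}
where the potential $W\ge0$ has two nondegenerate zeros $a_-$ and $a_+$. We call $u$ {\it minimal} if it is bounded and minimizes
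\[
J_\Omega(u)=\int_\Omega\Big(\frac12|\nabla u|^2+W(u)\Big)dx
\]
on every bounded open set $\Omega$, subject to its own boundary values.

For $m=1$ Savin \cite{Sa} proved the minimizing form of De Giorgi's conjecture: if $n\le7$, a minimal solution depends on one variable only. This is false for $n\ge8$ \cite{LWW}. For $m\ge2$ it is false already in the plane, and for a different reason. For maps $V:\R\to\R^m$ that go from $a_-$ to $a_+$, introduce the {\it Action} and the {\it Effective Potential}
\[
A(V)=\int_\R\Big(\frac12|V'|^2+W(V)\Big)ds,\qquad \cW(V)=A(V)-\sigma,\qquad \sigma=\min A .
\]
The zeros of $\cW$ are the {\it connections}. If $m\ge2$ there may be two of them, $e_-$ and $e_+$, that are not translates of each other. Alama, Bronsard and Gui \cite{ABG}, and without symmetry Schatzman \cite{Sc}, showed that there is then a minimal solution $\bu(s,t)$ which joins $a_-$ to $a_+$ in the variable $s$, and $e_-$ to $e_+$ in the variable $t$. We call it a {\it layer}. It minimizes
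\begin{equation}\label{calJ}
\cJ(V)=\int_\R\Big(\frac12\|\partial_tV(\cdot,t)\|^2+\cW(V(\cdot,t))\Big)dt ,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\R;\R^m)$.

An interface between two phases can therefore carry a second interface, between two connections. Alikakos and Fusco \cite{AF} extended the Caffarelli--C\'ordoba density estimates \cite{CC}, on which Savin's proof is built, to both levels of this hierarchy. On the second level they assume a reflection symmetry, and that the transition stays near the plane of reflection. The De Giorgi question for such potentials is whether, in low dimension, the layer is the only minimal solution that is not one-dimensional. We show that it is, provided the layer is unique and nondegenerate.

The first step needs no hypothesis on the connections. We call $u$ {\it asymptotically flat} if, along some sequence $R\to\infty$, the maps $u(R\,\cdot)$ converge in $L^1_{\rm loc}$ to a map equal to $a_+$ on a half-space and to $a_-$ on its complement.

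\begin{theoremA}
Let $u$ be minimal and nonconstant, and let $n\le7$ or let $u$ be asymptotically flat. Then, in suitable coordinates $x=(s,y)\in\R\times\R^{n-1}$, the interface of $u$ stays within distance $O(\log|y|)$ of the hyperplane $\{s=0\}$, and
\[
\int_{|y|<R}\Big(\frac12\|\nabla_yu(\cdot,y)\|^2+\cW(u(\cdot,y))\Big)dy\le CR^{n-2},\qquad R\ge1 .
\]
\end{theoremA}

Our main result is the following.

\begin{theoremB}
Suppose that, up to translations, there are exactly two connections and exactly one layer, all of them nondegenerate. Let $u$ be minimal, and let $n\le7$, or let $n=8$ and $u$ be asymptotically flat. Then, up to an isometry of $\R^n$, $u$ is one of
\[
a_\pm,\qquad e_\pm(x_1),\qquad \bu(x_1,x_2).
\]
\end{theoremB}

Both theorems rest on the decay of an excess. The position $g$ of the interface, defined by a suitable average, satisfies
\[
\Delta g=\dv f+\text{lower order terms},\qquad |f|\le C\times\text{excess}.
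\]
Since $f$ is bounded by the excess and not by its square root, $g$ can be mollified at an almost macroscopic scale with a negligible error in $L^1$. The model solution placed over the mollified graph is then glued to $u$ by linear interpolation. No monotonicity formula, Modica estimate or Lipschitz approximation is needed. The argument uses so little structure that it can be run twice, first for $u$ and then for the map $y\mapsto u(\cdot,y)$.

The second run meets a difficulty which is absent in the symmetric class. The zeros of $\cW$ form two lines of translates, and the linearization at the layer has no spectral gap, because the first interface is free to bend. We treat the height of the first interface as a second unknown, and show that it is almost harmonic too.

Two further results are worth singling out.
\begin{enumerate}
\item \underline{Density Estimates without Symmetry}

Suppose only that there are two nondegenerate connections, and let $u$ be as in Theorem A, with $n\ge3$. Then either $u$ is one-dimensional, or each connection occupies a definite fraction of every large ball of the hyperplane. In the second case the boundary between the two regions blows down to area-minimizing hypersurfaces, and the order $R^{n-2}$ in Theorem A is attained (Proposition \ref{density}).

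\item \underline{An Example}

The hypotheses of Theorem B hold for an explicit family of polynomial potentials on $\R^2$ (Proposition \ref{example}).
\end{enumerate}
Uniqueness and nondegeneracy of the layer is a hypothesis of Theorem B, and we do not prove that it is generic. We expect flat counterexamples for $n\ge9$, but we do not construct them.

The closest earlier results are planar. Fusco \cite{Fu} showed that, for finitely many nondegenerate connections, a minimal solution on $\R^2$ which stays away from $a_-$ and $a_+$ in two corresponding half-planes joins two translated connections. Sandier and Sternberg \cite{SS} proved that two-phase minimal solutions on $\R^2$ are one-dimensional when the connection is unique. Geng \cite{Ge} classified the planar minimizers of a particular potential; see also the account in \cite{AFG}. In higher dimension, rigidity was proved in \cite{AF,AF2} in the symmetric and localized class, for solutions that see only one connection.

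The scheme of excess decay is De Giorgi's. Deriving the harmonic approximation from the first variation is due to Allard \cite{Al}, and was adapted to the scalar equation by Wang \cite{Wa}. A comparison with a model solution over a regularized interface is used for the abelian Higgs model in \cite{DHP}. The calibration by the geodesic distance comes from \cite{FT,Ba}, and the view of layers as geodesics or orbits in a space of profiles from \cite{MS,Sm}.

Part I contains the flatness lemma and the proof of Theorem A. Part II contains the density estimates, the proof of Theorem B and the example.

\bigskip
\centerline{\underline{\bf PART I}}

\section{Theorem A}
\subsection{Hypotheses and Statement}

\begin{description}
\item[(HA)] $W\in C^3(\R^m;\R)$, $W\ge0$ and $\{W=0\}=\{a_-,a_+\}$. The Hessians $W_{uu}(a_\pm)$ are positive definite, and $W_u(u)\cdot u>0$ for $|u|$ large.
\item[(HB)] $u\in W^{1,2}_{\rm loc}\cap L^\infty(\R^n;\R^m)$, and $J_\Omega(u)\le J_\Omega(u+v)$ for every bounded open $\Omega$ and every $v\in W_0^{1,2}(\Omega;\R^m)$.
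\end{description}
Thus $u$ solves \eqref{system} and has bounded derivatives up to order three. A {\it profile} is a map $V:\R\to\R^m$ with $V'\in L^2$ and $V-a_\pm\in L^2(\R_\pm)$. Under (HA) the minimum $\sigma>0$ of $A$ over profiles is attained. A connection $e$ tends to $a_\pm$ exponentially, together with its derivatives, and $\|e'\|^2=\sigma$; see \cite[Chapter 2]{AFS}. We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\R;\R^m)$ and $|F|$ for the Lebesgue measure of a set $F$.

We use the following known facts about minimal solutions and minimal sets.
\begin{description}
\item[(F1)] \cite[Lemma 2.2]{AF} $J_{B_r(x)}(u)\le Cr^{n-1}$ for all $x$ and $r$.
\item[(F2)] \cite[Theorem A]{AF} Let $a\in\{a_-,a_+\}$, $0<\lambda<|a_+-a_-|$ and $\mu_0>0$. If $|B_1(x)\cap\{|u-a|>\lambda\}|\ge\mu_0$, then $|B_r(x)\cap\{|u-a|>\lambda\}|\ge cr^n$ for $r\ge1$, with $c>0$ independent of $x$.
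\item[(F3)] \cite{FT,Ba} Every sequence $R\to\infty$ has a subsequence along which $u(R\,\cdot)\to a_+\one_F+a_-\one_{\R^n\setminus F}$ in $L^1_{\rm loc}$. The set $F$ locally minimizes the perimeter, and the rescaled energy measures converge to $\sigma|D\one_F|$.
\item[(F4)] \cite[Chapter 17]{Gi} If $d\le7$, a set that locally minimizes the perimeter in $\R^d$ is empty, all of $\R^d$, or a half-space.
\end{description}

\begin{theoremA}
Assume {\rm(HA)} and {\rm(HB)}, with $n\ge2$ and $u$ nonconstant. Suppose that $n\le7$ or that $u$ is asymptotically flat. Then there are orthogonal coordinates $x=(s,y)$, a function $h:\R^{n-1}\to\R$ and constants $K,k>0$ such that
\begin{gather}
|u-a_\pm|+|\nabla u|+|\nabla^2u|\le Ke^{-k|s-h(y)|}\quad\text{for }\pm(s-h(y))\ge0,\label{A1}\\
|h(y)-h(y')|\le K\log(2+|y-y'|),\label{A2}\\
\int_{|y-y_0|<R}\Big(\frac12\|\nabla_yu(\cdot,y)\|^2+\cW(u(\cdot,y))\Big)dy\le KR^{n-2}\label{A3}
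\end{gather}
for all $y,y',y_0\in\R^{n-1}$ and $R\ge1$.
\end{theoremA}

\subsection{A Flatness Lemma}\label{sec:flat}

Let $d\ge2$ and $\tau>0$. A {\it field} on $\R^d$ is a triple $(p,G,\psi)$. Here $p\ge0$ is a continuous function, $G$ is a continuous map into the nonnegative symmetric $d\times d$ matrices, and $\psi:\R^d\to[0,\tau]$ is Lipschitz. With $\varrho=p+\frac12\tr G$ we require
\begin{description}
\item[(C1)] $\dv(\varrho I-G)=0$, and $\int_{B_r(x)}\varrho\le Cr^{d-1}$ for all $x$ and all $r\ge1$;
\item[(C2)] $v\cdot\nabla\psi\le p+\frac12Gv\cdot v$ a.e., for every $v\in\R^d$;
\item[(C3)] $\psi\le Cp$ where $\psi\le\frac34\tau$, and $\tau-\psi\le Cp$ where $\psi\ge\frac14\tau$.
\end{description}
By (C2) we have $|\nabla\psi|\le\varrho$. So the {\it excess density}
\[
\xi_\nu=\varrho-\partial_\nu\psi
\]
is nonnegative for every unit vector $\nu$. We write points as $(t,z)\in\R\times\R^{d-1}$, and $\xi$ for the excess density in the $t$-direction. Using (C2) with vectors of the form $(1,0)$, $(1,v')$ and $(0,v')$ we find
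\begin{equation}\label{pointwise}
\tr G_{zz}\le2\xi,\qquad |G_{tz}-\nabla_z\psi|\le C\xi,\qquad |\nabla_z\psi|^2\le4\varrho\,\xi .
\end{equation}

We shall consider sequences of translates and rotations of one fixed field, together with radii tending to infinity, and we suppress the index. By (C1) and (C3) the functions $\psi(r\,\cdot)$ are bounded in $BV_{\rm loc}$, and their limits have the form $\tau\one_F$. If the excess tends to zero, then $|D\one_F|=\partial_t\one_F$. Hence, along a subsequence,
\begin{equation}\label{halfspace}
r^{1-d}\int_{B_r}\xi\to0\quad\Longrightarrow\quad\psi(r\,\cdot)\to\tau\one_{\{t>c\}}\ \text{ in }L^1(B_1),\ \text{ for some }c\in[-1,1].
\end{equation}
A {\it flat sequence} is such a sequence of fields, with radii $R\to\infty$ and numbers $\cE$, for which
\[
\int_{B_{8R}}\xi+\frac1R\le\cE=o(R^{d-1}),\qquad\psi(R\,\cdot)\to\tau\one_{\{t>0\}}\ \text{ in }L^1(B_8).
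\]
We put $\delta^2=R^{1-d}\cE$ and $Q_\rho=\{\max(|t|,|z|)<\rho\}$. Let $\eta(t)=\eta_0(t/R)$, where $\eta_0$ is a fixed cutoff function equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $|z|<4R$ we define the position of the interface and the excess of the line through $z$ by
\begin{align*}
g(z)&=\frac1\tau\int\eta\,\big(\tau\one_{\{t>0\}}-\psi\big)\,dt,\\
b(z)&=R^{-d}+\int_{|t|<3R}\xi\,dt+\int_{R/2<|t|<3R}\Big(\varrho+\frac1R\big|\psi-\tau\one_{\{t>0\}}\big|\Big)dt .
\end{align*}
Note that
\begin{equation}\label{lineenergy}
\int_{|t|<3R}\varrho(t,z)\,dt\le\tau+b(z).
\end{equation}
For a fixed $\theta\in(0,\frac18)$ let
\[
\zeta_\rho=\min\big\{1,(\rho-\max(|t|,|z|))^+\big\},\qquad\chi=\text{the mean of $\zeta_\rho$ over }\rho\in(\theta R+1,2\theta R).
\]
Then $\chi=1$ on $Q_{\theta R}$, $\chi=0$ outside $Q_{2\theta R}$, and $|\nabla\chi|\le C/(\theta R)$. Constants $C$ never depend on $\theta$ or on the parameter $\beta$ below, but the terms $o(\cdot)$ may.

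Finally, $\kappa_\ell$ denotes a standard radial mollifier supported in a ball of radius $\ell$. Let $\Gamma_\ell$ be the difference between the fundamental solution of the Laplacian and its convolution with $\kappa_\ell$. By the mean value property it is supported in the same ball, and for any locally integrable $g$
\begin{equation}\label{kernel}
g-g*\kappa_\ell=\Gamma_\ell*\Delta g,\qquad\|\Gamma_\ell\|_{L^1}\le C\ell^2,\qquad\|\nabla\Gamma_\ell\|_{L^1}\le C\ell .
\end{equation}

\begin{lemma}\label{flat}
Along a flat sequence the following statements hold for large values of the index.
\begin{description}
\item[(a)] For each fixed $\beta\in(0,1)$, with $D_\beta=Q_{4R}\cap\{|t|>\beta R\}$,
\[
\int_{D_\beta}\varrho\le C\cE,\qquad\int_{D_\beta}\big|\psi-\tau\one_{\{t>0\}}\big|=o(R\cE).
\]
\item[(b)] $\int_{|z|<4R}b\le C\cE$ and $|\nabla g|\le C(\sqrt b+b)$.
\item[(c)] There are smooth functions $\hat g$ and vectors $a\in\R^{d-1}$, $|a|\le C\delta$, such that on $\{|z|<2R\}$
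\[
|\hat g|=o(R),\qquad|\nabla\hat g-a|\le C\delta\frac{|z|}R+o(\delta),\qquad\int|g-\hat g|\,dz=o(R\cE).
\]
\item[(d)] For each fixed $b_0>0$, the integral of $|\psi-\tau\one_{\{t>\hat g\}}|$ over $Q_{2R}\cap\{b>b_0\}$ is $o(R\cE)$.
\item[(e)] Suppose that, for some numbers $\cE'$,
\begin{equation}\label{comparison}
\int\chi\varrho\le\tau\int\chi(0,z)\Big(1+\frac12|\nabla\hat g|^2\Big)dz+\cE' .
\end{equation}
Then there are unit vectors $\nu$ with $\int_{B_{\theta R}}\xi_\nu\le C\theta^{d+1}\cE+\cE'+o(\cE)$.
\end{description}
\end{lemma}

\begin{proof}
(a) We treat $t>0$. If a unit vector $v$ makes an angle at most $\pi/4$ with the $t$-direction, then $(\partial_v\psi)^-\le C(|\nabla\psi|-\partial_t\psi)\le C\xi$. Let $x\in Q_{5R}\cap\{t>\beta R/2\}$. Integrate this inequality along the segments from $x-rv$ to $x$, where $0<r<\beta R/2$, and average over $v$ and $r$. The points $x-rv$ fill a cone in $B_{8R}\cap\{t>0\}$, on which the mean of $\psi$ tends to $\tau$, uniformly in $x$. Hence
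\[
\psi(x)\ge\tau-o(1)-C\int_{B_{8R}}\frac{\xi(x')}{|x-x'|^{d-1}}\,dx' .
\]
By the weak type estimate for the Riesz potential, the set of these $x$ with $\psi(x)<\tau/4$ has measure at most $C\cE^{d/(d-1)}=o(R\cE)$. So (C3) gives
\begin{equation}\label{minority}
\int_D(\tau-\psi)\le o(R\cE)+C\int_D\varrho\qquad\text{for }D\subset Q_{5R}\cap\{t>\beta R/2\}.
\end{equation}
If $\zeta$ is a cutoff function supported in such a set $D$, with $|\nabla\zeta|\le C_\beta/R$, then
\[
\int\zeta\varrho=\int\zeta\xi+\int(\tau-\psi)\,\partial_t\zeta\le\cE+o(\cE)+\frac{CC_\beta}R\int_D\varrho .
\]
Apply this to $d+1$ nested cutoff functions, starting from the bound in (C1). Since $\cE\ge1/R$, we obtain the first estimate. The second then follows from \eqref{minority}.

(b) The first estimate follows from (a). The second follows from $\tau\nabla g=-\int\eta\nabla_z\psi\,dt$, the last inequality in \eqref{pointwise}, and \eqref{lineenergy}.

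(c) The $t$-component of (C1) reads $\dv_zG_{tz}=\partial_t(\varrho-G_{tt})$. Multiply by $\eta$, integrate in $t$, and use \eqref{pointwise}. Since $|\varrho-G_{tt}|\le\varrho$, we get
\[
\Delta g=\dv f+f_0,\qquad|f|+R|f_0|\le Cb .
\]
By \eqref{kernel} and (b),
\begin{equation}\label{L1}
\int_{|z|<3R}|g-g*\kappa_\ell|\,dz\le C\ell\cE\qquad\text{for }\ell\le R .
\end{equation}
Let $\lambda=\delta^{1/(2d)}$ and $\hat g=g*\kappa_{\lambda R}$. Then \eqref{L1} gives the last estimate of (c). Next, $\hat g-\hat g*\kappa_R=(g-g*\kappa_R)*\kappa_{\lambda R}$. So \eqref{L1} with $\ell=R$ gives, on $\{|z|<2R\}$,
\[
R^{-1}|\hat g-\hat g*\kappa_R|+|\nabla(\hat g-\hat g*\kappa_R)|\le C\lambda^{-d}\delta^2=o(\delta).
\]
By (b) the mean of $|\nabla g|$ is at most $C\delta$, and by flatness the mean of $|g|$ is $o(R)$. Hence $\hat g*\kappa_R$ is $o(R)$, its gradient is at most $C\delta$, and its Hessian is at most $C\delta/R$. Take $a=\nabla(\hat g*\kappa_R)(0)$.

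(d) The set $\{b>b_0\}$ has measure at most $C\cE/b_0$. So the region $|t|<\beta R$ contributes at most $C\beta R\cE/b_0$. The rest contributes $o(R\cE)$, by (a) and because $|\hat g|=o(R)$. Since $\beta$ is arbitrary, (d) follows.

(e) Let $\hat\psi=\tau\one_{\{t>\hat g\}}$. For $|t|<\theta R$ we have $\chi(t,z)=\chi(0,z)$, and $\int\eta(\psi-\hat\psi)\,dt=\tau(\hat g-g)$. Therefore (a) and (c) give $\int(\psi-\hat\psi)\nabla\chi=o(\cE)$, that is,
\[
\int\chi\nabla\psi=\tau\int\chi(0,z)\,(1,-\nabla\hat g)\,dz+o(\cE).
\]
Take $\nu=(1,-a)/\sqrt{1+|a|^2}$. Then $1+\frac12|\nabla\hat g|^2-\nu\cdot(1,-\nabla\hat g)=\frac12|\nabla\hat g-a|^2+O(\delta^4)$. So \eqref{comparison} yields
\[
\int\chi\xi_\nu\le\frac\tau2\int\chi(0,z)|\nabla\hat g-a|^2dz+\cE'+o(\cE),
\]
and we conclude by (c).
\end{proof}

Minimality will be used through the next lemma.

\begin{lemma}\label{gluing}
Assume {\rm(HA)} and {\rm(HB)}. Let $v$ be bounded and locally Lipschitz. Let $\zeta$ have compact support, with $0\le\zeta\le1$ and $|\nabla\zeta|\le1$. Then
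\begin{multline*}
\int\zeta\Big(\frac12|\nabla u|^2+W(u)-\frac12|\nabla v|^2-W(v)\Big)dx\\
\le C\int_{\{0<\zeta<1\}}\big(|u-v|^2+|\nabla\zeta\cdot\nabla u|^2+|\nabla\zeta\cdot\nabla v|^2\big)dx .
\end{multline*}
\end{lemma}

\begin{proof}
Compare $u$ with $w=(1-\zeta)u+\zeta v$. Since $W_{uu}$ is bounded on bounded sets, $W(w)\le(1-\zeta)W(u)+\zeta W(v)+C\zeta(1-\zeta)|u-v|^2$. Now expand the square of $\nabla w=(1-\zeta)\nabla u+\zeta\nabla v+(v-u)\otimes\nabla\zeta$ and use convexity.
\end{proof}

\subsection{The Proof of Theorem A}

\step{1}{The Field}

For $q\in\R^m$ let $\varphi(q)$ be the minimum of $\sigma$ and of the infimum of $\int_0^T(\frac12|\gamma'|^2+W(\gamma))$ over all $T>0$ and all paths $\gamma$ from $a_-$ to $q$. Then $\varphi(a_-)=0$ and $\varphi(a_+)=\sigma$. The difference $|\varphi(q_1)-\varphi(q_2)|$ is at most the action of any path from $q_1$ to $q_2$. Using segments we get, on bounded sets,
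\begin{equation}\label{philip}
|\varphi(q_1)-\varphi(q_2)|\le C|q_1-q_2|\big(\sqrt{W(q_1)}+|q_1-q_2|\big).
\end{equation}
Set $d=n$, $\tau=\sigma$, $p=W(u)$, $G_{ij}=\partial_iu\cdot\partial_ju$ and $\psi=\varphi(u)$. This is a field. Indeed (C1) is the stress-energy identity together with (F1), (C2) follows by using the paths $r\mapsto u(x+rv)$, and (C3) follows from \eqref{philip}.

Fix $\lambda_0>0$ so small that $\Delta|u-a_\pm|^2\ge c|u-a_\pm|^2$ where $|u-a_\pm|\le\lambda_0$, and so that $2\lambda_0<|a_+-a_-|$. Let
\[
\cT=\{x:\ |u(x)-a_-|\ge\lambda_0,\ |u(x)-a_+|\ge\lambda_0\}.
\]
By the maximum principle $\cT$ is not empty. By the gradient bound, (F2) applies to both wells at every point of $\cT$. So $c=0$ in \eqref{halfspace} whenever the centers of the balls lie in $\cT$. Put
\[
X(x,r)=\min_{|\nu|=1}\ r^{1-n}\int_{B_r(x)}\xi_\nu .
\]
If $n\le7$, then (F2), (F3) and (F4) show that $u$ is asymptotically flat. In either case the convergence of the energy in (F3) gives radii $R_j\to\infty$ with
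\begin{equation}\label{start}
X(x,R_j)\to0\qquad\text{for every }x .
\end{equation}

\step{2}{Decay of the Excess}

\claim{1}
{\it There are $\vartheta\in(0,1)$ and $\Lambda>1$ such that, if $x\in\cT$ and $X(x,r)+\Lambda/r\le1/\Lambda$, then}
\[
X(x,\vartheta r)\le\vartheta^{3/2}\big(X(x,r)+\Lambda/r\big).
\]

\begin{proof}
Let $\vartheta=\theta/8$, with $\theta$ to be chosen, and suppose that the claim fails along a sequence $\Lambda\to\infty$. Translate $x$ to the origin and rotate the best direction to the $t$-direction. Put $R=r/8$ and $\cE=r^{n-1}(X(x,r)+\Lambda/r)$. A subsequence is flat, and $R^{n-2}=o(\cE)$.

Let $e$ be any connection and $v(t,z)=e(t-\hat g(z))$. Since $A(e)=\|e'\|^2=\sigma$, the energy of $v$ weighted with $\chi$ is at most $\sigma\int\chi(0,z)(1+\frac12|\nabla\hat g|^2)\,dz$. Moreover
\begin{equation}\label{mis1}
|u-v|^2\le C\big(p+|\psi-\sigma\one_{\{t>\hat g\}}|+e^{-k|t-\hat g|}\big).
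\end{equation}
Consider a line with $b(z)\le b_0$, where $b_0$ is small. On $(-3R,3R)$ the function $\psi(\cdot,z)$ never decreases by more than $b_0$. It is close to $0$ somewhere in $(-R,-R/2)$ and close to $\sigma$ somewhere in $(R/2,R)$. Choose $t_0\in(-R,R)$ with $\psi(t_0,z)=\sigma/2$. By (C3) we have $|\psi-\sigma\one_{\{t>t_0\}}|\le Cp$ on $(-3R,3R)$. By \eqref{lineenergy} it follows that $|g-t_0|\le C$, and
\[
\int_{-R}^R|\psi-\sigma\one_{\{t>\hat g\}}|\,dt\le C+\sigma|g-\hat g| .
\]
Together with \eqref{mis1} and Lemma \ref{flat}(c),(d) this gives
\[
\int_{Q_R}|u-v|^2\le CR^{n-1}+o(R\cE)=o(R\cE).
\]
Apply Lemma \ref{gluing} with $\zeta_\rho$ and average over $\rho$. The mean of the right hand side is at most $C(\theta R)^{-1}(o(R\cE)+R^{n-1})$. So \eqref{comparison} holds with $\cE'=o(\cE)$, and Lemma \ref{flat}(e) gives
\[
X(x,\theta R)\le(C\theta^2+o(1))\big(X(x,r)+\Lambda/r\big).
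\]
This is a contradiction if $\theta$ was chosen with $C\theta^2<\vartheta^{3/2}$.
\end{proof}

Fix $x\in\cT$ and iterate Claim 1 from the radius $R_j$ of \eqref{start}. For $r_i=\vartheta^iR_j$ we obtain $X(x,r_i)\le\vartheta^{3i/2}X(x,R_j)+C/r_i$, as long as $r_i$ exceeds a fixed constant. Letting $j\to\infty$ we conclude that
\begin{equation}\label{oneoverr}
X(x,r)\le C/r\qquad\text{for all }x\in\cT,\ r\ge1 .
\end{equation}

\step{3}{The Asymptotic Direction}

Where $\nabla\psi\ne0$ we have $\xi_\nu=(\varrho-|\nabla\psi|)+\frac12|\nabla\psi|\,\big|\nabla\psi/|\nabla\psi|-\nu\big|^2$. Hence
\[
|\nu-\nu'|^2|\nabla\psi|\le4(\xi_\nu+\xi_{\nu'}),\qquad\xi_\nu\le2\xi_{\nu'}+|\nu-\nu'|^2\varrho .
\]
By \eqref{oneoverr} and \eqref{halfspace}, $\int_{B_r(x)}|\nabla\psi|\ge cr^{n-1}$ for $x\in\cT$ and $r$ large. So the best directions for $B_r(x)$ and $B_{2r}(x)$ differ by at most $Cr^{-1/2}$, and they converge at this rate. The limit does not depend on $x$, since $B_r(x)\subset B_{2r}(x')$ for large $r$. We take it as the $s$-direction, and obtain
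\begin{equation}\label{fixed}
\int_{B_r(x)}(\varrho-\partial_s\psi)\le Cr^{n-2}\qquad\text{for all }x\in\cT,\ r\ge1 .
\end{equation}

\step{4}{Localization}

By \eqref{fixed} and \eqref{halfspace}, $\psi(x+r\,\cdot)\to\sigma\one_{\{s>0\}}$ in $L^1_{\rm loc}$ as $r\to\infty$, uniformly in $x\in\cT$. Apply this at two points $x,x'\in\cT$ with $r=|x-x'|$. It shows that $|s-s'|\le\frac12|x-x'|$ if $r$ is large. So, for some $r_0$ and every $(s_0,y_0)\in\cT$, the two cones
\[
\{\pm(s-s_0)>|y-y_0|+r_0\}
\]
do not meet $\cT$. They are connected, and therefore $|u-a_\pm|<\lambda_0$ on them. In particular every line in the $s$-direction meets $\cT$, at a point $(s_0(y),y)$ say. The maximum principle on balls contained in the cones, and interior estimates, give \eqref{A1} with $s_0$ in place of $h$.

Write $U(y)=u(\cdot,y)$ and $\varrho_1=\frac12\|\nabla U\|^2+\cW(U)$. Then $\varrho_1=\int_\R(\varrho-\partial_s\psi)\,ds$, and \eqref{A3} follows from \eqref{fixed} and the exponential decay.

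\step{5}{The Height}

For a profile $V$ set
\begin{equation}\label{h0}
\bh_0(V)=\frac1\sigma\int_\R\big(\sigma\one_{\{s>0\}}-\varphi(V)\big)ds,
\end{equation}
and let $h=\bh_0(U)$. Then $|h-s_0|\le C$, so \eqref{A1} holds. Integrating the stress-energy identity in $s$ gives
\begin{equation}\label{noether}
\dv_y\langle\nabla U,\partial_sU\rangle=0,\qquad\dv_y\big(\varrho_1I-\langle\partial_iU,\partial_jU\rangle\big)=0 .
\end{equation}
By \eqref{pointwise} we have $|\sigma\nabla h+\langle\nabla U,\partial_sU\rangle|\le C\varrho_1$. Hence $\Delta h=\dv f$ with $|f|\le C\varrho_1$.

Let $h_r=h*\kappa_r$. The kernel $\Gamma_{2r}-\Gamma_r$ is smooth, so scaling and \eqref{A3} give
\[
|h_r-h_{2r}|+r|\nabla(h_r-h_{2r})|\le C\qquad\text{for }r\ge1 .
\]
Also $|\nabla h|\le C\|\nabla U\|$ by \eqref{philip}. Thus $h$ is Lipschitz, and $\nabla h_r\to0$ as $r\to\infty$ by \eqref{A3}. Summing over dyadic scales, and using \eqref{kernel}, we obtain
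\begin{equation}\label{hr}
|\nabla h_r|\le\frac Cr,\qquad|h-h_r|\le C\log(2+r),\qquad\int_{|y|<R}|h-h_r|\le CrR^{n-2}
\end{equation}
for $1\le r\le R$. The choice $r=1+|y-y'|$ gives \eqref{A2}. The proof of Theorem A is complete.\qed

\bigskip
\centerline{\underline{\bf PART II}}

\section{Theorem B}
\subsection{Hypotheses and Statement}

\begin{description}
\item[(hb)] Up to translations there are exactly two connections $e_-$, $e_+$. The kernel in $L^2(\R;\R^m)$ of $-\frac{d^2}{ds^2}+W_{uu}(e_\pm)$ is spanned by $e_\pm'$.
\end{description}
Let $\cO_\pm$ be the set of translates of $e_\pm$. Distances between profiles are taken in $L^2$. A map $V(s,t)$ is {\it admissible} if $V-e_-\in W^{1,2}(\R\times(-T,T))$ for all $T$, and $\dist(V(\cdot,t),\cO_\pm)\to0$ as $t\to\pm\infty$. From now on $\tau$ is the infimum of \eqref{calJ} over admissible maps, and a {\it layer} is a minimizer.

Under (HA) and (hb) there is a layer $\bu$ which is a bounded solution of \eqref{system} and converges exponentially at infinity (\cite{Sc}; see \cite{Fu,MS} for general $m$). More precisely, for a suitable choice of the representatives $e_\pm$,
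\begin{equation}\label{exp}
|\bu-e_\pm|+|\nabla(\bu-e_\pm)|+|\nabla^2(\bu-e_\pm)|\le Ke^{-k(|s|+|t|)}\qquad\text{for }\pm t\ge0 .
\end{equation}
We fix such a layer. Clearly $\tau>0$. The quantities $\frac12\|\partial_t\bu\|^2-\cW(\bu)$ and $\langle\partial_t\bu,\partial_s\bu\rangle$ are independent of $t$ and vanish at infinity, so
\begin{equation}\label{conserved}
\int_\R\|\partial_t\bu\|^2dt=\tau,\qquad\langle\partial_t\bu,\partial_s\bu\rangle=0 .
\end{equation}
\begin{description}
\item[(hc)] Every layer is a translate of $\bu$. If $\Delta\phi=W_{uu}(\bu)\phi$ on $\R^2$, $\partial_t\phi\in L^2(\R^2)$ and $\phi\in L^2(\R\times(-T,T))$ for all $T$, then $\phi$ is a linear combination of $\partial_s\bu$ and $\partial_t\bu$.
\end{description}

\begin{theoremB}
Assume {\rm(HA)}, {\rm(HB)}, {\rm(hb)} and {\rm(hc)}. Suppose that $n\le7$, or that $n=8$ and $u$ is asymptotically flat. Then, up to an isometry of $\R^n$, $u$ is equal to $a_\pm$, to $e_\pm(x_1)$, or to $\bu(x_1,x_2)$.
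\end{theoremB}

\noindent\underline{Note}: All these maps are minimal, as one sees by restricting a competitor to lines or planes. The same slicing shows that a minimal solution stays minimal when dummy variables are added. So we may assume $n\ge3$.

\subsection{The Effective Problem}

In this subsection and the next we do not use (hc). We let $u$ be as in Theorem A, with $d=n-1\ge2$ and $U(y)=u(\cdot,y)$. From now on balls and cylinders lie in $\R^d$. For a map $V$ from $\R^d$ to the profiles we write $\varrho[V]=\frac12\|\nabla V\|^2+\cW(V)$.

\step{1}{Profiles}

Let $\cK$ be the set of profiles $V\in C^{1,1}$ such that, for some $c\in\R$,
\[
|V-a_\pm|+|V'|+|V''|\le Ke^{-k|s-c|}\qquad\text{for }\pm(s-c)\ge0 .
\]
We fix $K$ and $k$ so that $\cK$ contains the connections, all $U(y)$ and $\bu(\cdot,t)$, and the segments from each $U(y)$ to its nearest points in $\cO_\pm$. Modulo translations $\cK$ is compact in $W^{1,2}$. So on $\cK$ closeness in $L^2$ implies closeness in $W^{1,2}$ and in $L^\infty$. We have
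\begin{equation}\label{coercive}
\dist(V,\cO_-\cup\cO_+)^2\le C\,\cW(V)\qquad\text{for }V\in\cK .
\end{equation}
Away from $\cO_\pm$ this holds by compactness. Near $\cO_\pm$ it follows from Taylor's formula at the nearest connection $e$, because (HA) and (hb) give a spectral gap on the orthogonal complement of $e'$. Also, for $V_1,V_2\in\cK$,
\begin{equation}\label{semiconvex}
\cW\le\cW(V_1)+\cW(V_2)+C\|V_1-V_2\|^2\qquad\text{on the segment }[V_1,V_2].
\end{equation}

\step{2}{The Field}

Let $\Phi(V)$ be the minimum of $\tau$ and of the infimum of $\int_0^T(\frac12\|\gamma'\|^2+\cW(\gamma))$ over all $T>0$ and all paths $\gamma$ from a point of $\cO_-$ to $V$. Then $\Phi$ is invariant under translations, $\Phi=0$ on $\cO_-$ and $\Phi=\tau$ on $\cO_+$. As for \eqref{philip}, we obtain from \eqref{semiconvex} that on $\cK$
\begin{equation}\label{Philip}
|\Phi(V_1)-\Phi(V_2)|\le C\|V_1-V_2\|\Big(\sqrt{\cW(V_1)}+\sqrt{\cW(V_2)}+\|V_1-V_2\|\Big).
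\end{equation}
We now reset the notation of Section \ref{sec:flat}:
\[
p=\cW(U),\qquad G_{ij}=\langle\partial_iU,\partial_jU\rangle,\qquad\psi=\Phi(U),\qquad\varrho=\varrho[U].
\]
This is a field on $\R^d$. Indeed (C1) follows from \eqref{noether} and \eqref{A3}, (C2) from the definition of $\Phi$, and (C3) from \eqref{coercive} and \eqref{Philip}. We translate $\bu$ in $t$ so that
\begin{equation}\label{normalize}
\int_\R\big(\tau\one_{\{t>0\}}-\Phi(\bu(\cdot,t))\big)dt=0 .
\end{equation}

\step{3}{The Height}

We correct the height \eqref{h0} so that it vanishes at both connections:
\[
\bh(V)=\bh_0(V)-\Big(1-\frac{\Phi(V)}\tau\Big)\bh_0(e_-)-\frac{\Phi(V)}\tau\,\bh_0(e_+).
\]
Then $\bh(V(\cdot-c))=\bh(V)+c$ and $\bh(e_\pm)=0$. By \eqref{philip} and \eqref{Philip}, on $\cK$,
\begin{equation}\label{hlip}
|\bh(V_1)-\bh(V_2)|\le C\big(\|V_1-V_2\|+\|V_1-V_2\|^2\big).
\end{equation}
Moreover $\|V(\cdot-c)-V\|^2\le C\min(|c|,c^2)$ for $V\in\cK$. From \eqref{coercive} and \eqref{hlip} we get
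\begin{equation}\label{star}
\|U-e_-(\cdot-\bh(U))\|^2\le C(p+\psi),\qquad\|U-e_+(\cdot-\bh(U))\|^2\le C(p+\tau-\psi).
\end{equation}
Indeed the left hand sides are bounded, so only the case of a small right hand side matters.

Our competitors have the form $V=V^0(\cdot-\bar h)$. Here $\bar h(y)$ is Lipschitz, and either $V^0\equiv e_\pm$ or $V^0(y)=\bu(\cdot,\gamma(y))$ with $\gamma$ Lipschitz. By \eqref{conserved}, with $\mu=\|\partial_sV^0\|^2$,
\begin{equation}\label{split}
\varrho[V]=\varrho[V^0]+\frac12\mu|\nabla\bar h|^2,\qquad\langle\nabla V,\partial_sV\rangle=-\mu\nabla\bar h .
\end{equation}
Because of the exponential decay in $s$, Lemma \ref{gluing} applies to $V$ with a cutoff function $\zeta=\zeta(y)$. The next lemma bounds the cost of the height. The functions $\zeta_\rho$ and $\chi$ are those of Section \ref{sec:flat}.

\begin{lemma}\label{height}
Fix $\theta\in(0,\frac18)$. Consider a sequence $R\to\infty$, in one of the following two situations:
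\begin{description}
\item[(i)] $0<\cE=\int_{B_{8R}}\varrho=o(R^{d-1})$, and $V^0\equiv e_-$ or $V^0\equiv e_+$;
\item[(ii)] the sequence is flat, and $V^0(t,z)=\bu(\cdot,t-\hat g(z))$.
\end{description}
Suppose that there are Lipschitz functions $\bar h$ with
\begin{equation}\label{need}
\int_{Q_R}|\nabla\bar h|^2\le C\cE,\qquad\int_{Q_R}\|U-V^0(\cdot-\bar h)\|^2=o(R\cE).
\end{equation}
Then, along a subsequence,
\[
\int\chi\varrho\le\int\chi\,\varrho[V^0]+C\theta^d\cE+o(\cE).
\]
\end{lemma}

\begin{proof}
Put $V=V^0(\cdot-\bar h)$, $w=U-V$ and $M=\frac12(U+V)$. We have
\[
\langle\nabla U,\partial_sU\rangle-\langle\nabla V,\partial_sV\rangle=\langle\nabla w,\partial_sM\rangle+\langle\nabla M,\partial_sw\rangle .
\]
An integration by parts in $s$ and \eqref{split} give
\begin{equation}\label{current}
\langle\nabla U,\partial_sU\rangle=-\mu\nabla\bar h+\nabla\langle w,\partial_sM\rangle-2\langle w,\nabla\partial_sM\rangle .
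\end{equation}
The left hand side is divergence free, by \eqref{noether}. Moreover $\int_{Q_R}\|\nabla\partial_sM\|^2\le CR^{d-1}$. For $V$ this is clear from \eqref{exp} and \eqref{need}. For $U$ it follows from \eqref{A3} and the interior estimate for the equation $\Delta\partial_iu=W_{uu}(u)\partial_iu$.

Multiply \eqref{current} by $(\nabla\zeta)(y/R)$, where $\zeta\in C_c^\infty(Q_1)$, and integrate. The Cauchy--Schwarz inequality and \eqref{need} give
\[
\int\mu\nabla\bar h\cdot(\nabla\zeta)(y/R)\,dy=o\big((R^d\cE)^{1/2}\big).
\]
After subtracting their means, the functions $(R^{2-d}\cE)^{-1/2}\,\bar h(R\,\cdot)$ are bounded in $W^{1,2}(Q_1)$. Also $\mu(R\,\cdot)\to\sigma$ boundedly and almost everywhere. So a subsequence converges in $L^2$ to a harmonic function. Scaling back, we find harmonic functions $H$ with
\[
\int_{Q_R}|\nabla H|^2\le C\cE,\qquad\int_{Q_R}|\bar h-H|^2=o(R^2\cE).
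\]
In particular $\int_{Q_{2\theta R}}|\nabla H|^2\le C\theta^d\cE$.

Let $\lambda=\theta^{d+1}$ and $h_\rho=\bar h+\omega_\rho(H-\bar h)$. Here $\omega_\rho=1$ on $Q_{\rho-2\lambda R}$, $\omega_\rho=0$ outside $Q_{\rho-\lambda R}$, and $|\nabla\omega_\rho|\le1/(\lambda R)$. The mean of $\int_{Q_\rho}|\nabla h_\rho|^2$ over $\rho\in(\theta R+1,2\theta R)$ is at most
\[
C(\theta^d+\lambda/\theta)\cE+o(\cE)\le C\theta^d\cE+o(\cE).
\]
Apply Lemma \ref{gluing} with $\zeta_\rho$ and the competitor $V^0(\cdot-h_\rho)$, which equals $V$ where $0<\zeta_\rho<1$. Use \eqref{split} and average over $\rho$. With $N=\nabla\max(|t|,|z|)$, the remaining error is at most
\[
\frac C{\theta R}\int_{Q_{2\theta R}\setminus Q_{\theta R}}\big(\|w\|^2+\|\partial_NU\|^2+\|\partial_NV\|^2\big).
\]
The last two terms have integral at most $C\cE$. In case (i) this is obvious. In case (ii), where $|z|>|t|$ the vector $N$ is a $z$-direction, and we use \eqref{pointwise} and $|\nabla\hat g|\le C\delta$. Where $|t|>|z|$ we have $|t|\ge\theta R$, and we use Lemma \ref{flat}(a) and \eqref{exp}. So the error is $o(\cE)$.
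\end{proof}

\subsection{Density Estimates without Symmetry}

\begin{proposition}\label{density}
Assume {\rm(hb)}, and let $u$ be as in Theorem {\rm A}, with $d=n-1\ge2$. Every sequence $R\to\infty$ has a subsequence along which
\[
\psi(R\,\cdot)\to\tau\one_F\ \text{ in }L^1_{\rm loc},\qquad R\varrho(R\,\cdot)\rightharpoonup\tau|D\one_F|\ \text{ as measures},
\]
where $F\subset\R^d$ locally minimizes the perimeter. Either $u(s,y)=e_\pm(s-c)$ for some $c$, or the origin lies in the support of $|D\one_F|$ for every such $F$. In the second case, for every $\lambda>0$ and all large $R$,
\[
\big|B_R\cap\{\dist(U,\cO_\pm)<\lambda\}\big|\ge cR^{n-1},\qquad\int_{B_R}\varrho\ge cR^{n-2},
\]
for both signs and with $c>0$ independent of $R$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $\psi(R\,\cdot)\to\tau\one_F$ and $R\varrho(R\,\cdot)\rightharpoonup\varrho_\infty$. Since $|\nabla\psi|\le\varrho$, we have $\varrho_\infty\ge\tau|D\one_F|$.

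Fix $0<r_1<r_2$. Let $\chi_0$ be the radial function equal to $1$ on $B_{r_1}$, equal to $0$ outside $B_{r_2}$, and linear in $|y|$ in between. Let $F_1$ be a bounded smooth set, and let $\gamma$ be the signed distance from the boundary of $RF_1$, positive inside. For $\lambda\in(0,r_2)$ put $\bar h=\bh(U)*\kappa_{\lambda R}$. By \eqref{hr} and $|\nabla\psi|\le\varrho$,
\[
|\nabla\bar h|\le\frac C{\lambda R},\qquad\int_{B_{r_2R}}|\bh(U)-\bar h|\le C\lambda R^d,
\]
where for the moment $C$ may depend on $r_1$ and $r_2$. Let $V=\bu(\cdot-\bar h,\gamma)$. By \eqref{split} and the coarea formula, $R^{1-d}\int\chi_0(y/R)\varrho[V]\,dy\to\tau\int\chi_0\,d|D\one_{F_1}|$. By \eqref{star} and \eqref{exp},
\[
\|U-V\|^2\le C\big(p+|\psi-\tau\one_{RF_1}|+e^{-k|\gamma|}+|\bh(U)-\bar h|\big).
\]
Apply Lemma \ref{gluing} with $\zeta=\min\{1,(\rho-|y|)^+\}$ and average over $\rho\in(r_1R,r_2R)$. Let $R\to\infty$ and then $\lambda\to0$. This gives
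\[
\int\chi_0\,d\varrho_\infty\le\tau\int\chi_0\,d|D\one_{F_1}|+C\,\big|(F\triangle F_1)\cap(B_{r_2}\setminus B_{r_1})\big| .
\]
By approximation the same holds for every $F_1$ of locally finite perimeter. The choice $F_1=F$ gives $\varrho_\infty=\tau|D\one_F|$. The choice of any $F_1$ equal to $F$ outside $B_{r_1}$ shows that $F$ is minimizing.

Now put $Y(r)=r^{1-d}\int_{B_r}\varrho$.

\claim{2}
{\it There are $\vartheta\in(0,1)$ and $\Lambda>1$ such that $Y(\vartheta r)\le\frac12Y(r)$ whenever $r\ge\Lambda$ and $Y(r)\le1/\Lambda$.}

\medskip
Let $\vartheta=\theta/8$ and suppose that this fails along a sequence $\Lambda\to\infty$. With $R=r/8$ we have $0<\cE=\int_{B_{8R}}\varrho=o(R^{d-1})$. We may assume that $\{\psi>\tau/2\}$ fills at most half of $B_{8R}$, the other case being symmetric. The coarea formula and the relative isoperimetric inequality give
\[
|B_{8R}\cap\{\psi>\tfrac34\tau\}|\le C\cE^{d/(d-1)}=o(R\cE).
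\]
By (C3), \eqref{hlip} and \eqref{star}, the conditions \eqref{need} hold for $V^0\equiv e_-$ and $\bar h=\bh(U)$. Lemma \ref{height} yields $Y(\theta R)\le(C\theta+o(1))Y(r)$. This is a contradiction if $C\theta<\frac12$, and Claim 2 is proved.

Suppose that the origin is outside the support of $|D\one_F|$ for some limit $F$. Then $Y\to0$ along a sequence of radii tending to infinity. Iterating Claim 2 from these radii we get $Y(r)=0$ for all large $r$. So $\varrho\equiv0$, and $U$ is a constant element of $\cO_-\cup\cO_+$.

Otherwise the origin lies on the boundary of every limit $F$. The last assertion then follows from the classical volume and perimeter density estimates for minimizing sets \cite{Gi}, together with \eqref{coercive} and \eqref{A3}.
\end{proof}

\subsection{The Proof of Theorem B}

\step{1}{Stability of the Layer}

\begin{lemma}\label{stable}
Assume {\rm(hc)}. For every $L$ there are $b_0,C>0$ with the following property. Let $V:\R\to\cK$ be $L$-Lipschitz as a map into $L^2$. Suppose that, for $\pm t$ large, $V$ is constant and lies in $\cO_\pm$, and that $b=\cJ(V)-\tau\le b_0$. Then there are $g_*\in\R$ and a function $h_*(t)$ such that $w_*(t)=V(t)-\bu(\cdot-h_*(t),t-g_*)$ satisfies
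\[
\sup_t\|w_*\|\le1,\qquad\int_\R\big(\|w_*\|^2+|h_*'|^2\big)dt\le Cb .
\]
\end{lemma}

\begin{proof}
{\it Uniform closeness.} Take a sequence with $b\to0$. Translate in $t$ and $s$ so that $\Phi(V(0))=\tau/2$ and $\bh(V(0))=0$. On every interval the action of $V$ is at least the increment of $\Phi(V)$, and therefore it is at most this increment plus $b$. A subsequence converges in $W^{1,2}(\R)$, locally uniformly in $t$, to a path $V_\infty$. On every interval the action of $V_\infty$ is at most the increment of $\Phi(V_\infty)$. So $\Phi(V_\infty)$ is nondecreasing and $\cJ(V_\infty)\le\tau$.

The function $\cW(V_\infty)$ is integrable and uniformly continuous, and hence tends to zero at infinity. By \eqref{coercive} and the monotonicity of $\Phi(V_\infty)$, the path $V_\infty$ is admissible. Thus it is a layer, and by (hc) a translate of $\bu$. For $T$ large the action of $V$ on $\{|t|>T\}$ is small. So $\cW(V)$ is uniformly small there, and $V$ stays near $\cO_\pm$. We conclude that, after a translation in $t$,
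\begin{equation}\label{unif}
\sup_t\ \inf_c\|V(t)(\cdot+c)-\bu(\cdot,t)\|_{W^{1,2}}\to0\qquad\text{as }b\to0 .
\end{equation}

{\it Modulation.} The function $\mu(t)=\|\partial_s\bu(\cdot,t)\|^2$ is bounded away from zero. By \eqref{unif} and the implicit function theorem, for every small $g_*$ there is a Lipschitz function $h(t)$ such that $w(t)=V(t+g_*)(\cdot+h(t))-\bu(\cdot,t)$ is small in $W^{1,2}(\R)$ and
\begin{equation}\label{orth1}
\langle w(t),\partial_s\bu(\cdot,t)\rangle=0\qquad\text{for all }t .
\end{equation}
Fix $t_1$ with $\partial_t\bu(\cdot,t_1)\ne0$. By the intermediate value theorem we can choose $g_*=o(1)$ so that also
\begin{equation}\label{orth2}
\langle w(t_1),\partial_t\bu(\cdot,t_1)\rangle=0 .
\end{equation}
Then $\sup_t\|w(t)\|_{W^{1,2}}=o(1)$. By \eqref{exp}, $w$ and $h'$ decay exponentially in $t$.

{\it Expansion.} Put $\tilde V=\bu+w$ and $N^2=\|w\|^2_{W^{1,2}(\R^2)}+\int|h'|^2dt$. We have
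\[
\cJ(V)=\cJ(\tilde V)-\int h'\langle\partial_t\tilde V,\partial_s\tilde V\rangle\,dt+\frac12\int|h'|^2\|\partial_s\tilde V\|^2dt .
\]
By \eqref{conserved} and \eqref{orth1}, $\langle\partial_t\tilde V,\partial_s\tilde V\rangle=-2\langle w,\partial_s\partial_t\bu\rangle+\langle\partial_tw,\partial_sw\rangle$. Since $\bu$ solves \eqref{system}, Taylor's formula gives
\begin{equation}\label{expand}
b=\tfrac12\cQ(w,h')+o(N^2),
\end{equation}
where
\[
\cQ(w,q)=\int_{\R^2}\big(|\nabla w|^2+W_{uu}(\bu)w\cdot w\big)+\int_\R\big(4q\langle w,\partial_s\partial_t\bu\rangle+\mu q^2\big)dt .
\]
It remains to show that, under \eqref{orth1} and \eqref{orth2},
\begin{equation}\label{gap}
\cQ(w,q)\ge c\big(\|w\|^2_{W^{1,2}(\R^2)}+\|q\|_{L^2}^2\big).
\end{equation}
The lemma then follows from \eqref{expand}, with $h_*(t)=h(t-g_*)$.

{\it Coercivity.} The same expansion, applied to small perturbations of the minimizer $\bu$, shows that $\cQ\ge0$ under \eqref{orth1} alone. For $|t|$ large, \eqref{orth1} and (hb) give a spectral gap in $s$. For $|s|$ large, $W_{uu}(\bu)$ is positive definite. And $\partial_s\partial_t\bu$ decays exponentially. Hence \eqref{gap} holds if we add to the left hand side a weakly continuous quadratic form in $w$. So, if \eqref{gap} fails, a weak limit of a normalized sequence provides a pair $(w,q)\ne0$ that satisfies both constraints and has $\cQ(w,q)=0$.

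Let $h=\int_0^tq$ and $\phi=w-h\,\partial_s\bu$. Any $\phi_0\in C_c^\infty(\R^2;\R^m)$ can be written as $w_0-h_0(t)\partial_s\bu$, with $w_0$ satisfying \eqref{orth1} and with $w_0,h_0$ compactly supported in $t$. Since $\partial_s\bu$ solves the linearized equation, a direct computation shows that the bilinear form of $\cQ$ at $(w,q)$ and $(w_0,h_0')$ equals
\[
\int_{\R^2}\big(\nabla\phi\cdot\nabla\phi_0+W_{uu}(\bu)\phi\cdot\phi_0\big).
\]
It vanishes, because $(w,q)$ is a null vector of a nonnegative form. So $\phi$ solves the linearized equation, and $\partial_t\phi=\partial_tw-q\,\partial_s\bu-h\,\partial_s\partial_t\bu\in L^2(\R^2)$. By (hc), $\phi=\alpha_1\partial_s\bu+\alpha_2\partial_t\bu$. Taking the inner product with $\partial_s\bu(\cdot,t)$ gives $h\equiv-\alpha_1$. Thus $q=0$ and $w=\alpha_2\partial_t\bu$, and \eqref{orth2} forces $\alpha_2=0$. This contradiction proves \eqref{gap}.
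\end{proof}

\step{2}{The Height along a Flat Sequence}

\claim{3}
{\it Along any flat sequence there are functions $\bar h$ that satisfy \eqref{need} with $V^0=\bu(\cdot,t-\hat g(z))$.}

\begin{proof}
Let $\gamma_0(t)=\bh(\bu(\cdot,t))$. By \eqref{exp} and \eqref{hlip}, $\gamma_0$ and $\gamma_0'$ decay exponentially. Define
\[
h(t,z)=\bh(U(t,z))-\gamma_0(t-g(z)),\qquad\bar h=h*\kappa_1 .
\]
Call $z$ {\it good} if $b(z)\le b_1$, where $b_1$ is a small constant, and {\it bad} otherwise.

Let $z$ be good. By the definition of $b$ there is $T\in(2R,3R)$ such that $p+|\psi-\tau\one_{\{t>0\}}|\le Cb(z)$ at $t=\pm T$. Let $V(t)=U(t,z)$ for $|t|\le T$. On $T\le\pm t\le T+1$ continue $V$ linearly to the nearest point of $\cO_\pm$, and let it be constant afterwards. By \eqref{lineenergy}, \eqref{coercive} and \eqref{semiconvex} we have $\cJ(V)-\tau\le Cb(z)$. So Lemma \ref{stable} provides $g_*$, $h_*$ and $w_*$.

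The action of $V$ on $\{|t|>R/2\}$ is at most $Cb(z)$. On the other hand $\bu(\cdot,t)$ stays away from $\cO_\pm$ for $t$ in a fixed interval. By \eqref{coercive} this forces $|g_*|\le R/2+C$. Therefore \eqref{normalize}, \eqref{exp} and \eqref{Philip} give
\[
\tau|g-g_*|\le\int\eta\,\big|\Phi(V)-\Phi(\bu(\cdot,t-g_*))\big|\,dt+Ce^{-cR}\le C\sqrt{b(z)} .
\]
Next,
\[
h-h_*=\big[\bh(U)-\bh(\bu(\cdot-h_*,t-g_*))\big]+\big[\gamma_0(t-g_*)-\gamma_0(t-g)\big].
\]
So $\int_{-2R}^{2R}|h-h_*|^2dt\le Cb(z)$, by \eqref{hlip}. We also have
\[
\int_\R\|\bu(\cdot,t-c)-\bu(\cdot,t)\|^2dt\le C\min(|c|,c^2).
\]
It follows that, for good $z$ and $|c|\le1$,
\begin{align}
\int_{|t|<R+2}|h(t+c,z)-h(t,z)|^2dt&\le Cb(z),\label{dt}\\
\int_{|t|<R}\|U-\bu(\cdot-h,t-\hat g)\|^2dt&\le Cb(z)+C|g-\hat g| .\label{goodmis}
\end{align}

Let $z$ be bad. Then \eqref{dt} still holds, because $|\partial_th|\le C\|\partial_tU\|+|\gamma_0'(t-g)|$ and, by \eqref{lineenergy}, the integral of the square of this is at most $C(1+b(z))\le Cb(z)$. Moreover \eqref{star} and \eqref{exp} give
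\[
\|U-\bu(\cdot-h,t-\hat g)\|^2\le C\big(p+|\psi-\tau\one_{\{t>\hat g\}}|+e^{-k|t-\hat g|}+\gamma_0(t-g)^2\big).
\]
So the left hand side of \eqref{goodmis} is at most $Cb(z)+C\int_{-R}^R|\psi-\tau\one_{\{t>\hat g\}}|\,dt$. Integrating in $z$ over the good and the bad lines, and using Lemma \ref{flat}(b),(c),(d), we obtain
\begin{equation}\label{mis2}
\int_{Q_R}\|U-V^0(\cdot-h)\|^2=o(R\cE).
\end{equation}

Finally, for every $z$ and every $v\in\R^{d-1}$ with $|v|\le1$,
\begin{multline*}
\int_{|t|<R+2}|h(t,z+v)-h(t,z)|^2dt\\
\le C\int_0^1\!\!\int_{|t|<R+2}\|\nabla_zU(t,z+rv)\|^2dt\,dr+C\min\big(1,|g(z+v)-g(z)|^2\big).
\end{multline*}
By \eqref{pointwise} and Lemma \ref{flat}(b), the right hand side is at most $C\int_0^1b(z+rv)\,dr$. Together with \eqref{dt} this shows that $\int_{Q_R}|h(\cdot+y)-h|^2\le C\cE$ for $|y|\le1$. Hence
\[
\int_{Q_R}\big(|\nabla\bar h|^2+|h-\bar h|^2\big)\le C\cE,
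\]
and \eqref{need} follows from \eqref{mis2}.
\end{proof}

\step{3}{Conclusion}

Let $u$ satisfy the hypotheses of Theorem B, and suppose that it is neither constant nor of the form $e_\pm(s-c)$. Theorem A applies. By Proposition \ref{density}, the origin lies on the boundary of every blow-down $F$. Consequently $c=0$ in \eqref{halfspace} for balls centered at the origin. Put
\[
X(r)=\min_{|\nu|=1}\ r^{1-d}\int_{B_r}\xi_\nu .
\]

\claim{4}
{\it There are $\vartheta\in(0,1)$ and $\Lambda>1$ such that $X(\vartheta r)\le\frac12(X(r)+r^{-d})$ whenever $r\ge\Lambda$ and $X(r)\le1/\Lambda$.}

\begin{proof}
Let $\vartheta=\theta/8$, and suppose that the claim fails along a sequence $\Lambda\to\infty$. Put $R=r/8$ and $\cE=r^{d-1}X(r)+1/R$. After rotations, a subsequence is flat. By \eqref{conserved},
\[
\int\chi\,\varrho[V^0]\le\tau\int\chi(0,z)\Big(1+\frac12|\nabla\hat g|^2\Big)dz\qquad\text{for }V^0=\bu(\cdot,t-\hat g).
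\]
So Claim 3 and Lemma \ref{height} give \eqref{comparison} with $\cE'=C\theta^d\cE+o(\cE)$. By Lemma \ref{flat}(e),
\[
X(\theta R)\le(C\theta+o(1))\big(X(r)+r^{-d}\big).
\]
This is a contradiction if $C\theta<\frac12$.
\end{proof}

Since $d\le7$, every blow-down $F$ is a half-space, by (F4). The convergence of the energy in Proposition \ref{density} gives radii $R_j\to\infty$ with $X(R_j)\to0$. Iterate Claim 4 from $R_j$ and let $j\to\infty$. We obtain $X(r)\le Cr^{-d}$ for all large $r$. Thus there are unit vectors $\nu_r$ with
\[
\int_{B_r}\xi_{\nu_r}\le C/r .
\]
Any limit $\nu$ of $\nu_r$ satisfies $\xi_\nu\equiv0$. Take $\nu$ as the $t$-direction. By \eqref{pointwise} we have $\nabla_zU=0$, so $u=u(s,t)$. Moreover $\varrho=\partial_t\psi$. Hence $\psi$ is nondecreasing and $\cJ(u)\le\tau$.

As the blow-downs are not trivial, $\psi$ goes from $0$ to $\tau$. Also $\cW(U)\to0$ as $|t|\to\infty$, because this function is integrable and uniformly continuous. By \eqref{coercive} the map $u(s,t)$ is admissible. So it is a layer, and by (hc) it is a translate of $\bu$. The proof of Theorem B is complete.\qed

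\medskip
\noindent\underline{Note}: The dimension was used only through (F4). The conclusion holds for every $n$, provided that $u$ is asymptotically flat and one of the sets $F$ of Proposition \ref{density} is a half-space.

\section{An Example}

The following potentials are of the kind introduced by Witten \cite{Wi}: a field $w$ condenses, with either sign, inside the interface of a field $v$.

\begin{proposition}\label{example}
For all small $\epsilon>0$, hypotheses {\rm(HA)}, {\rm(hb)} and {\rm(hc)} hold for
\[
W(v,w)=\frac12(1-v^2)^2+\frac12(3v^2-2)w^2+\frac{w^4}{4\epsilon}.
\]
\end{proposition}

\begin{proof}
Write $w=\sqrt\epsilon\,\omega$, so that $W=W_0(v)+\epsilon P(v,\omega)$ with
\[
W_0=\tfrac12(1-v^2)^2,\qquad P=\tfrac12(3v^2-2)\omega^2+\tfrac14\omega^4\ge\tfrac12\omega^2-\tfrac92W_0 .
\]
This gives (HA), with $a_\pm=(\pm1,0)$. Truncation decreases the energy, so all connections and layers satisfy $|v|\le1$ and $|\omega|\le\sqrt2$. We consider only such maps. For them the Hessian in the variables $(v,w)$ is
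\[
W_{uu}=\diag\big(6v^2-2,\ 3v^2-2+3\omega^2\big)+O(\sqrt\epsilon).
\]
All constants below are independent of $\epsilon$.

\step{1}{Connections}

The connection of $W_0$ is $\tanh s$. With $S=\sech s$,
\[
\int\Big(\tfrac12\omega'^2+P(\tanh s,\omega)\Big)ds=\tfrac12\int\big(\omega'^2+(1-2S^2)\omega^2\big)+\tfrac14\int(\omega^2-S^2)^2-\tfrac14\int S^4 .
\]
The first integral on the right is a nonnegative form whose kernel is spanned by $S$. So the minimizers of the left hand side are $\omega=\pm S$.

Let $V$ be a profile with $\cW(V)\le b_0\epsilon$. Comparison with $(\tanh s,\sqrt\epsilon S)$, and the lower bound for $P$, show that $\|\omega\|_{W^{1,2}}\le C$ and that the $W_0$-action of $v$ exceeds its minimum by at most $C\epsilon$. Hence, if $b_0$ and $\epsilon$ are small, a translate of $(v,\omega)$ is as close as we like to $(\tanh s,\pm S)$ in $W^{1,2}$. There $W_{uu}$ is uniformly close to $\diag(6\tanh^2s-2,1)$. The corresponding operator is coercive on the orthogonal complement of $(S^2,0)$.

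Taylor's formula at a connection now shows that each of the two neighbourhoods contains at most one connection up to translations, and that it is nondegenerate. Both contain one, by the symmetry $w\mapsto-w$. This proves (hb). It also gives $\dist(V,\cO_-\cup\cO_+)^2\le C\cW(V)$ whenever $\cW(V)\le b_0\epsilon$. Linear interpolation between the two connections gives $\tau\le C\epsilon$. With \eqref{Philip} we conclude that
\begin{equation}\label{unifC3}
\min(\Phi,\tau-\Phi)\le C\,\cW .
\end{equation}

\step{2}{The Limit of the Layers}

Along any layer $\bu$ we have $\frac d{dt}\Phi=\frac12\|\partial_t\bu\|^2+\cW$. Translate so that $\Phi=\tau/2$ at $t=0$. By \eqref{unifC3} the action of $\bu$ outside $(-t,t)$ is at most $C\epsilon e^{-ct}$. By integration in $t$ and interior estimates, there are $e_\pm\in\cO_\pm$ with
\begin{equation}\label{unifexp}
|\bu-e_\pm|\le C\sqrt\epsilon\,e^{-c|t|}\qquad\text{for }\pm t\ge0 .
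\end{equation}
Translate in $s$ so that the first component of $e_+$ vanishes at $0$. As $\epsilon\to0$, $v\to\tanh s$ uniformly, and $\omega$ decays exponentially in $s$, uniformly in $t$ and $\epsilon$. After a further bounded translation we may assume $\bu(0,0)=0$. Along a subsequence $\omega$ converges uniformly to a function $\omega_*$ with $\omega_*(0,0)=0$. It is a local minimizer of $\int(\frac12|\nabla\omega|^2+P(\tanh s,\omega))$, and tends exponentially to $\pm S$ as $t\to\pm\infty$.

The maximum and the minimum of two such scalar minimizers are again minimizers. By the strong maximum principle the two are therefore strictly ordered or identical. So $\omega_*$ is determined by $\omega_*(0,0)=0$, and comparison with its translates gives $\partial_t\omega_*>0$. In particular, for small $\epsilon$,
\[
\det\nabla\bu(0,0)=\sqrt\epsilon\,\big(\partial_t\omega_*(0,0)+o(1)\big)\ne0 .
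\]

\step{3}{Uniqueness and Nondegeneracy}

Suppose that (hc) fails along a sequence $\epsilon\to0$. Let $\phi\ne0$ be either the difference of two layers normalized as above, or a solution of the linearized equation as in (hc). In the second case we subtract a combination of $\partial_s\bu$ and $\partial_t\bu$. So in both cases
\[
\Delta\phi=B\phi,\qquad\phi(0,0)=0,\qquad\partial_t\phi\in L^2(\R^2),
\]
where $B$ is symmetric and converges uniformly to
\[
B_*=\diag\big(6\tanh^2s-2,\ 3\tanh^2s-2+3\omega_*^2\big).
\]
By \eqref{unifexp} we have $|B-B_\pm(s)|\le Ce^{-c|t|}$ for $\pm t\ge0$. The operator $-\frac{d^2}{ds^2}+B_\pm$ has only one eigenvalue near or below zero. This eigenvalue is zero, because the kernel contains either $e_\pm'$ or the difference of two translates of $e_\pm$. Hence, for a fixed $s_1$,
\[
\int_\R\big(|\partial_s\phi|^2+B\phi\cdot\phi\big)ds\ge\max\Big\{-Ce^{-c|t|}\|\phi\|^2,\ c\|\phi\|^2-C\int_{|s|<s_1}|\phi|^2ds\Big\}.
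\]
Also $\|\phi(\cdot,t)\|^2\le C\int_{-1}^1\|\phi\|^2dt+C(1+|t|)\int\|\partial_t\phi\|^2dt$. Multiply the equation by $\phi$ and by a cutoff function in $t$ whose scale tends to infinity. The terms containing the derivative of the cutoff tend to zero, since $\partial_t\phi\in L^2$. For $T$ large and fixed, the contribution of $|t|>T$ can be absorbed, and we get
\[
\int_\R\|\partial_t\phi\|^2dt+\int_{-T}^T\|\phi\|^2dt\le C\int_{|s|<s_1,\,|t|<T}|\phi|^2 .
\]
Normalize the last integral to $1$. A subsequence converges locally in $C^1$ to a solution $(\phi_1,\phi_2)\ne0$ of $\Delta\phi=B_*\phi$. It has the integrability required in (hc) and vanishes at the origin.

Separation of variables gives $\phi_1=\alpha_1S^2$. The coefficient in the equation for $\phi_2$ is at least $\frac12$ outside a compact set, so $\phi_2\in W^{1,2}(\R^2)$. This equation has the positive solution $\partial_t\omega_*\in W^{1,2}(\R^2)$, and therefore $\phi_2=\alpha_2\partial_t\omega_*$. Evaluation at the origin gives $\alpha_1=\alpha_2=0$. This contradiction proves (hc).
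\end{proof}

\end{document}
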